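\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true, citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Sph{\mathbb S}
\def\Null{\mathcal N}
\def\Pol{\mathcal R}
\def\Har{\mathcal H}
\def\expec{\mathbb E}
\def\p{\partial}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dive}{div}

\begin{document}
\title[The cross section determines a scatterer]
{Autocorrelation based imaging: the differential cross section
determines a scatterer up to a translation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A distant detector that records only intensities, or only the autocorrelation of its own signal, measures the modulus of the scattering amplitude $A(\lambda,\theta,\omega)$ and loses the phase. Translating the scatterer leaves $|A|$ unchanged, and it is an old question whether this is the only ambiguity. We prove that in $\R^3$ it is, when $|A|$ is known on an open set of frequencies and directions. The result covers every bounded real refractive index that is constant outside a compact set, every smooth sound-soft or sound-hard obstacle, and every bounded, compactly supported real potential with finite non-zero scattering length. A Riemannian metric in which waves are nowhere faster than in the background is determined up to an isometry. No reference object, superposition of incident waves or near field measurement is used. The phase is recovered from conservation of energy, and the corresponding statement in the Born approximation is false. As a consequence, the empirical autocorrelations of scattered white noise determine the scatterer with probability one.
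\end{abstract}

\maketitle

\section{Introduction}

Imaging with noise usually relies on cross correlations between sensors that share a clock. If the sensors are not synchronized, or if a single sensor is moved from place to place, each record can be correlated only with itself. This yields a power spectrum and no phase. The same loss occurs in optics and in quantum mechanics, where the measured quantity is an intensity.

Helin, Lassas, Oksanen and Saksala \cite{HLOS} showed that correlations of a wave driven by white noise stabilize to a deterministic quadratic expression in the response of the medium, and that the response can be recovered exactly from this expression. We study the analogous question when only autocorrelations of scattered waves are available. The deterministic problem that arises is the classical phase problem of inverse scattering.

We consider five classes of scatterers in $\R^3$, at frequency $\lambda>0$.
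\begin{enumerate}[(a)]
\item \emph{Media}: $\Delta u+\lambda^2(1+q)u=0$, where $q$ is real, bounded and compactly supported, and $\inf(1+q)>0$.
\item \emph{Sound-soft obstacles}: $\Delta u+\lambda^2u=0$ outside $\overline\Omega$ and $u=0$ on $\p\Omega$. Here $\Omega\ne\emptyset$ is a bounded open set with smooth boundary and connected exterior.
\item \emph{Sound-hard obstacles}: the same, with $\p_\nu u=0$ on $\p\Omega$.
\item \emph{Potentials}: $\Delta u+\lambda^2u=Vu$, where $V$ is real, bounded and compactly supported.
\item \emph{Slow metrics}: $\Delta_gu+\lambda^2u=0$, where $g$ is a smooth Riemannian metric with $g\ge e$ everywhere and $g=e$ outside a compact set. Here $e$ is the Euclidean metric.
\end{enumerate}
Trapped rays are allowed. Let $\Sph$ be the unit sphere. The scattering amplitude $A$ is defined by
\[
u(\lambda,r\theta,\omega)=e^{i\lambda r\theta\cdot\omega}
+\frac{e^{i\lambda r}}{r}A(\lambda,\theta,\omega)+O(r^{-2}),
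\qquad \theta,\omega\in\Sph,\quad r\to\infty,
\]
and $|A|^2$ is the differential cross section. Translating the scatterer by $x_0$ replaces $A$ by
\begin{equation}\label{eq:translation}
e^{i\lambda x_0\cdot(\omega-\theta)}A(\lambda,\theta,\omega),
\end{equation}
so the cross section does not see the position.

Suppose that the scatterer is illuminated by the plane wave $W(t-\omega\cdot x)$, where $W$ is an unknown realization of Gaussian white noise on $\R$. A distant sensor in the direction $\theta$ has a known frequency response $\varphi\in C_0^\infty(\R\setminus\{0\})$, which is real, even and not identically zero. Up to a delay and the factor $1/r$, it records
\begin{equation}\label{eq:signal}
Y(t)=\langle W,h(t-\cdot)\rangle,\qquad
h(t)=\frac1{2\pi}\int_\R e^{-i\lambda t}\varphi(\lambda)A(\lambda,\theta,\omega)\,d\lambda .
\end{equation}
Our data are the empirical autocorrelations
\begin{equation}\label{eq:data}
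C_T(t,\theta,\omega)=\frac1T\int_0^TY(s+t)Y(s)\,ds,\qquad t\in\R,\quad T>0.
\end{equation}
The realization $W$ may change from one pair $(\theta,\omega)$ to another.

We say that a potential has \emph{finite scattering length} if its resolvent has no pole at $\lambda=0$. Then $A(0,\theta,\omega)$ is a real constant, and its negative is the scattering length.

\begin{theorem}\label{th:passive}
Consider a scatterer in one of the classes (a)--(e). In class (d), assume that the scattering length is finite and non-zero. Let $\mathbb D$ be a countable dense subset of a non-empty open set in $\Sph\times\Sph$. With probability one, the autocorrelations \eqref{eq:data} for $(\theta,\omega)\in\mathbb D$ determine the scatterer within its class, up to a translation in (a)--(d) and up to an isometry in (e).
\end{theorem}

As $T\to\infty$, the data converge to a limit that determines $|A|$ where $\varphi\neq0$. Theorem \ref{th:passive} thus reduces to the following deterministic statement, which is our main result.

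\begin{theorem}\label{th:main}
Let $A_1$ and $A_2$ be the amplitudes of two scatterers from the same class (a)--(e). In class (d), assume that the first potential has finite non-zero scattering length. Suppose that
\[
|A_1(\lambda,\theta,\omega)|=|A_2(\lambda,\theta,\omega)|
\]
on a non-empty open subset of $(0,\infty)\times\Sph\times\Sph$. Then in the classes (a)--(d) the second scatterer is a translate of the first. In class (e) the amplitudes differ by the factor in \eqref{eq:translation}, and $(\R^3,g_1)$ and $(\R^3,g_2)$ are isometric.
\end{theorem}

This is an effect of multiple scattering. In the Born approximation one measures $|\hat q|$, which does not distinguish $f_1*f_2$ from $f_1*f_2(-\,\cdot)$, nor a scatterer from its image under $x\mapsto-x$. In crystallography the latter symmetry is called Friedel's law. Applying Theorem \ref{th:main} to a scatterer and its image shows when the law holds exactly.

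\begin{corollary}
A scatterer in one of the classes (a)--(d), as in Theorem \ref{th:passive}, satisfies $|A(\lambda,\theta,\omega)|=|A(\lambda,-\theta,-\omega)|$ identically if and only if it has a centre of symmetry.
\end{corollary}

The classes (a), (b) and (c) are treated without any extra hypothesis. The condition in (d) holds for every non-zero $V\ge0$, and for $tV$ with $V\neq0$ arbitrary and $t\in\R$ outside a discrete set. We do not settle the case of zero or infinite scattering length, the case of anisotropic metrics that violate $g\ge e$, or the problem at a single frequency.

\subsection{Outline of the paper}
Section \ref{sec:direct} describes the amplitude as a function of complex frequencies and directions. In Section \ref{sec:stability} we prove that the autocorrelations are statistically stable and deduce Theorem \ref{th:passive} from Theorem \ref{th:main}. Section \ref{sec:phase} contains the main step. There conservation of energy is used to recover the phase, order by order at $\lambda=0$, up to a term $\psi(\lambda,\theta)-\psi(\lambda,\omega)$. Theorem \ref{th:main} is proved in Section \ref{sec:deterministic}. The appendix states the known theorems that we quote and proves a lemma from function theory.

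\subsection{Previous literature}
For correlation based imaging we refer to \cite{GP}. Our argument resembles that of \cite{HLOS} in outline: pass to a deterministic limit by ergodicity, extract the linear response from the quadratic data, and apply a uniqueness theorem for the response. In \cite{HLOS} the data give the inner products of all pairs of waves, and non-radiating sources supply known reference waves. Here no inner product of two different waves is measured. Its place is taken by the Gram matrix of the far fields, which conservation of energy adds to the amplitude as an internal reference wave. For metrics our last step is the uniqueness theorem of \cite{HLOS}, which rests on the Boundary Control method \cite{BK}.

The passage from the cross section to the amplitude is the subject of \cite[Ch.~X]{CS}. The idea of using unitarity for it is classical. Newton \cite{Newton} and Martin \cite{Martin} treated symmetric amplitudes at a fixed energy under a smallness condition. Crichton \cite{Crichton} found ambiguities, and Itzykson and Martin \cite{IM} studied them for entire amplitudes. Bessis and Martin \cite{BM} used data at all energies. These works concern spherically symmetric scatterers, or at least kernels with $A(\theta,\omega)=A(\omega,\theta)$. For a general scatterer the antisymmetric part of the phase is also unknown. It carries the translations, and it is the main issue in Section \ref{sec:phase}. That multiple scattering carries information on triple products of amplitudes is familiar in crystallography \cite{Lipscomb}. The recovery of a function from its triple correlation, which appears in Lemma \ref{lem:triple}, is also known \cite{YI}.

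For obstacles, Kress and Rundell \cite{KR} pointed out the invariance \eqref{eq:translation} and reconstructed shapes numerically from $|A|$. Uniqueness of the shape is known for smooth convex obstacles from high frequency asymptotics \cite{Majda}, and for small balls \cite{LZ}. Uniqueness theorems for general scatterers have used other or additional measurements. Klibanov \cite{Kli} and Klibanov and Romanov \cite{KliRom} use point sources and near fields. Novikov uses the modulus of the total field \cite{Nov1}, or repeats the experiment with known background scatterers \cite{Nov2}. Xu, Zhang and Zhang \cite{XZZ} use superpositions of two plane waves, and Zhang and Guo \cite{ZG} add a reference ball. To our knowledge, it has not been shown before that the cross section alone determines a general medium, obstacle or potential up to a translation.

\section{The direct problem}\label{sec:direct}

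The measure $dp$ on $\Sph$ is normalized to have total mass one. The dot product on $\C^3$ is bilinear, and we set
\[
\Sigma=\{\theta\in\C^3:\theta\cdot\theta=1\},\qquad
\Null=\{k\in\C^3:k\cdot k=0\}.
\]
Both varieties are irreducible. Let $\Pol$ be the ring of complex valued polynomial functions on $\Sph\times\Sph$. It is the coordinate ring of the smooth variety $\Sigma\times\Sigma$. For kernels on $\Sph\times\Sph$ we write
\[
F^\dagger(\theta,\omega)=\overline{F(\omega,\theta)},\qquad
(F\circ G)(\theta,\omega)=\int_\Sph F(\theta,p)G(p,\omega)\,dp .
\]
A kernel is Hermitian if $F^\dagger=F$. Products written without $\circ$ are pointwise.

In each class the equation reads $\mathcal Lu=\lambda^2u$, where $\mathcal L$ is self-adjoint and equals $-\Delta$ outside a compact set. We use the following standard facts, see \cite[Ch.~3 and 4]{DZ}. The resolvent $R(\lambda)=(\mathcal L-\lambda^2)^{-1}$, acting on compactly supported functions, continues meromorphically from $\im\lambda>0$ to $\C$. It has no poles on $\R\setminus\{0\}$. For real $\lambda\neq0$, the operator with kernel $2i\lambda A$ plus the identity is unitary on $L^2(\Sph)$. This expresses conservation of energy and gives
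\begin{equation}\label{eq:unitarity}
A-A^\dagger=2i\lambda\,A\circ A^\dagger .
\end{equation}

Choose real $\chi_1,\chi_2\in C_0^\infty(\{|x|<r_0\})$ with $\chi_1=1$ near the scatterer and $\chi_2=1$ near $\supp\chi_1$. Then
\begin{equation}\label{eq:u}
u=(1-\chi_1)e^{i\lambda\omega\cdot x}-R(\lambda)[\Delta,\chi_1]e^{i\lambda\omega\cdot x}.
\end{equation}
Applying $\Delta+\lambda^2$ to $1-\chi_2$ times the last term, and taking the far field, we obtain
\begin{equation}\label{eq:A}
A(\lambda,\theta,\omega)=\frac1{4\pi}\int
\big([\Delta,\chi_2]e^{-i\lambda\theta\cdot x}\big)\,
R(\lambda)[\Delta,\chi_1]e^{i\lambda\omega\cdot x}\,dx .
\end{equation}

\begin{lemma}\label{lem:analytic}
The amplitude is meromorphic in $\lambda\in\C$ and holomorphic in $(\theta,\omega)\in\Sigma\times\Sigma$. Its Laurent coefficients at $\lambda=0$ belong to $\Pol$. For fixed $\lambda>0$ and $\omega\in\Sph$,
\begin{equation}\label{eq:type}
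|A(\lambda,\theta,\omega)|\le C_\lambda e^{r_0\lambda|\theta|},\qquad\theta\in\Sigma .
\end{equation}
In the classes (b), (c) and (e) there are no poles in $\im\lambda>0$, and there
\begin{equation}\label{eq:upper}
|A(\lambda,\theta,\omega)|\le C(1+|\lambda|)^2(\im\lambda)^{-2}e^{2r_0\im\lambda},
\qquad\theta,\omega\in\Sph .
\end{equation}
\end{lemma}
\begin{proof}
All claims are read off from \eqref{eq:A}. For the last one, note that $\mathcal L\ge0$ and that the distance from $\lambda^2$ to $[0,\infty)$ is at least $(\im\lambda)^2$.
\end{proof}

In particular, $|A|^2$ is real analytic on $(0,\infty)\times\Sph\times\Sph$. The hypothesis of Theorem \ref{th:main} therefore implies $|A_1|=|A_2|$ on this whole set.

For obstacles and metrics we need the leading term at low frequency.

\begin{lemma}\label{lem:rayleigh}
In the classes (b), (c) and (e), with $g\ne e$ in the last case,
\[
A=\lambda^m(c+\theta\cdot B\omega)+O(\lambda^{m+1}),
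\]
where $m\geq0$, $c\in\R\setminus\{0\}$ and $B$ is a real symmetric matrix. The integer $m$ and the sign of $c$ depend only on the class, and $3c$ is not an eigenvalue of $B$.
\end{lemma}
\begin{proof}
For obstacles this is the Rayleigh approximation \cite{DK}. In class (b), $m=0$, $B=0$ and $-c>0$ is the capacity. In class (c), $m=2$, $4\pi c=-|\Omega|$, and $4\pi B$ is the sum of $|\Omega|I$ and the virtual mass tensor, which is positive.

In class (e), put $\rho=\sqrt{\det g}$ and $\gamma=\rho g^{-1}$, so that $\dive(\gamma\nabla u)+\lambda^2\rho u=0$. Then
\[
4\pi A=\int e^{-i\lambda\theta\cdot x}\big(\lambda^2(\rho-1)u+i\lambda\theta\cdot(\gamma-I)\nabla u\big)\,dx .
\]
The resolvent has no pole at zero, since by the maximum principle no non-zero $g$-harmonic function tends to zero at infinity. We have $R(0)\Delta\chi_1=-\chi_1$ and $R(\lambda)\Delta\chi_1=-\chi_1-\lambda^2R(\lambda)\chi_1$. Hence \eqref{eq:u} gives $u=1+i\lambda\alpha+O(\lambda^2)$. Here $\alpha=\omega\cdot x+w$ is real, $g$-harmonic and linear in $\omega$, with $w=O(|x|^{-1})$ and $\nabla w=O(|x|^{-2})$. Thus $m=2$ and
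\[
4\pi c=\int(\rho-1)\,dx>0,\qquad
4\pi B\omega=\int(I-\gamma)\nabla\alpha\,dx .
\]
The matrix $B$ is symmetric by \eqref{eq:unitarity}.

Let $j=\gamma\nabla\alpha-\omega$. It is divergence free, so $\int j\cdot\nabla w\,dx=0$. Also
\[
(I-\gamma)\nabla\alpha=\nabla w-j=(\gamma^{-1}-I)(\omega+j).
\]
Pairing with $j$ gives $\int j\cdot(\gamma^{-1}-I)\omega\,dx=-\int j\cdot\gamma^{-1}j\,dx$. Pairing with $\omega$ then gives
\[
4\pi\,\omega\cdot B\omega=\int\omega\cdot(\gamma^{-1}-I)\omega\,dx-\int j\cdot\gamma^{-1}j\,dx .
\]
All eigenvalues of $g$ are at least one, so $\gamma^{-1}=g/\rho\le\rho I$. Therefore $B\le cI$.
\end{proof}

\section{The stochastic inverse problem and statistical stability}\label{sec:stability}

The argument in this section is that of \cite[Sec.~3]{HLOS}, in a simpler setting.

\begin{proposition}\label{prop:stability}
With probability one, for all $(\theta,\omega)\in\mathbb D$ and all rational $t$,
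\[
\lim_{T\to\infty}C_T(t,\theta,\omega)
=\frac1{2\pi}\int_\R e^{-i\lambda t}\varphi(\lambda)^2|A(\lambda,\theta,\omega)|^2\,d\lambda .
\]
\end{proposition}
\begin{proof}
Fix $\theta$, $\omega$ and $t$. We have $A(-\lambda,\theta,\omega)=\overline{A(\lambda,\theta,\omega)}$ for real $\lambda\neq0$, so $h$ in \eqref{eq:signal} is a real Schwartz function. Hence $Y$ is a centred stationary Gaussian process. Its covariance $\varrho(t)=\int h(t+s)h(s)\,ds$ is the right-hand side of the claim, and it is a Schwartz function. Put $Z_s=Y(s+t)Y(s)-\varrho(t)$. The formula for Gaussian fourth moments gives
\[
\expec\, Z_sZ_{s+r}=\varrho(r)^2+\varrho(r+t)\varrho(r-t).
\]
By Theorem \ref{th:ergodic} in the appendix, the time average of $Z_s$ tends to zero almost surely. There are only countably many triples $(t,\theta,\omega)$.
\end{proof}

By continuity and Fourier inversion, the limits determine $|A|$ on a non-empty open subset of $(0,\infty)\times\Sph\times\Sph$. Thus Theorem \ref{th:passive} follows from Theorem \ref{th:main}.

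\section{Reduction to an inverse problem with phase}\label{sec:phase}

In this section $A_1$ and $A_2$ are formal Laurent series in $\lambda$ with coefficients in $\Pol$. The operations $\circ$ and $\dagger$ and complex conjugation treat $\lambda$ as a real parameter.

\begin{definition}
The series $A_1$ and $A_2$ are \emph{gauge equivalent} if there is a formal series $\psi(\lambda,\theta)=\sum_{j\ge1}\lambda^j\psi_j(\theta)$, with real polynomial coefficients $\psi_j$, such that
\begin{equation}\label{eq:gauge}
A_2=e^{i\psi(\lambda,\theta)-i\psi(\lambda,\omega)}A_1 .
\end{equation}
\end{definition}

\begin{definition}
A non-zero real symmetric kernel $P\in\Pol$ is \emph{admissible} if the set of common zeros of $P$ and $P\circ P$ in $\Sigma\times\Sigma$ is empty or has complex dimension at most two.
\end{definition}

\begin{theorem}\label{th:phase}
Suppose that $A_1$ and $A_2$ satisfy \eqref{eq:unitarity}, that $A_1\bar A_1=A_2\bar A_2$, and that both have the form $\lambda^mP+O(\lambda^{m+1})$ with the same $m\ge0$ and the same admissible $P$. Then $A_1$ and $A_2$ are gauge equivalent.
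\end{theorem}

Before the proof we explain how the reference wave enters. By \eqref{eq:unitarity},
\begin{equation}\label{eq:EF}
A=E+iF,\qquad E=\tfrac12(A+A^\dagger),\qquad F=\lambda\,A\circ A^\dagger,
\end{equation}
where $E$ and $F$ are Hermitian. The kernel $F$ is $\lambda$ times the Gram matrix of the functions $A(\lambda,\theta,\cdot)$. We have $|A(\theta,\omega)|=|E+iF|$ and $|A(\omega,\theta)|=|E-iF|$, with $E$ and $F$ evaluated at $(\theta,\omega)$. So the cross section determines the two quantities
\begin{equation}\label{eq:invariants}
|E|^2+|F|^2\qquad\text{and}\qquad \im(\bar EF).
\end{equation}
The second one records the interference of $E$ with $F$. At low frequency $F$ has finite rank to leading order, and this makes the interference term rigid.

Let $\Har_a$ be the space of spherical harmonics of degree $a$, so that $\Pol=\bigoplus_{a,b}\Har_a\otimes\Har_b$. We use the following fact.
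\begin{itemize}
\item[($*$)] The product of non-zero elements of $\Har_a\otimes\Har_b$ and $\Har_{a'}\otimes\Har_{b'}$ has components only in degrees at most $a+a'$ in $\theta$ and at most $b+b'$ in $\omega$. Its component of bidegree $(a+a',b+b')$ is non-zero.
\end{itemize}
Indeed, the top component of a bihomogeneous polynomial on $\C^3\times\C^3$ is zero exactly when the polynomial vanishes on the irreducible variety $\Null\times\Null$.

\begin{lemma}\label{lem:linear}
Let $P$ be admissible, and let $H\in\Pol$ be real and antisymmetric. Suppose that
\begin{equation}\label{eq:linear}
H\,(P\circ P)=P\,(H\circ P+P\circ H).
\end{equation}
Then $H=(\psi(\theta)-\psi(\omega))P$ for a real polynomial $\psi$.
\end{lemma}
\begin{proof}
The rational function
\[
\phi=\frac HP=\frac{H\circ P+P\circ H}{P\circ P}
\]
is regular outside a set of codimension at least two in the smooth affine variety $\Sigma\times\Sigma$. Hence $\phi\in\Pol$. It is real and antisymmetric, and
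\begin{equation}\label{eq:phi}
\phi\,(P\circ P)=H\circ P+P\circ H .
\end{equation}

Let $\ell$ be the degree of $P$ in either variable. Then $P\circ P$ has degree at most $\ell$ in each variable. Its component of bidegree $(\ell,\ell)$ is the kernel of $(P\Pi)^\dagger(P\Pi)$, where $\Pi$ is the orthogonal projection onto $\Har_\ell$. This component is not zero, because $P\Pi\ne0$.

Suppose that $\phi$ has a non-zero component of bidegree $(a,b)$ with $a,b\ge1$. Among these choose one with $a+b$ maximal. By ($*$), the left side of \eqref{eq:phi} has a non-zero component of bidegree $(a+\ell,b+\ell)$. The right side has no such component, since $H\circ P$ has degree at most $\ell$ in $\omega$ and $P\circ H$ has degree at most $\ell$ in $\theta$. Thus $\phi$ is a function of $\theta$ plus a function of $\omega$. Antisymmetry gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:phase}]
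Suppose that $A_2-A_1=\lambda^{m+j}D+O(\lambda^{m+j+1})$ with $j\ge1$. Decompose both series as in \eqref{eq:EF}. Then $F_1$ and $F_2$ have the leading term $\lambda^{2m+1}P\circ P$, and
\[
F_2-F_1=\lambda^{2m+1+j}(D\circ P+P\circ D^\dagger)+O(\lambda^{2m+2+j}).
\]
Since $2m+1+j>m+j$, we have $E_2-E_1=\lambda^{m+j}D+O(\lambda^{m+j+1})$, and $D$ is Hermitian.

Compare the first quantity in \eqref{eq:invariants} at order $\lambda^{2m+j}$. This gives $P\re D=0$. Hence $D=iH$ with $H$ real and antisymmetric. Compare the second quantity at order $\lambda^{3m+1+j}$. This gives
\[
\im\big(\bar D\,(P\circ P)+P\,(D\circ P+P\circ D)\big)=0,
\]
which is \eqref{eq:linear}. By Lemma \ref{lem:linear}, $H=(\psi_j(\theta)-\psi_j(\omega))P$.

Multiply $A_2$ by $\exp(-i\lambda^j(\psi_j(\theta)-\psi_j(\omega)))$. This preserves all the hypotheses, and the new series agrees with $A_1$ up to $O(\lambda^{m+j+1})$. Induction on $j$ completes the proof.
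\end{proof}

Non-zero real constants are admissible. So are the leading terms in Lemma \ref{lem:rayleigh}.

\begin{lemma}\label{lem:admissible}
Let $c\in\R\setminus\{0\}$, and let $B$ be a real symmetric matrix that does not have the eigenvalue $3c$. Then $P=c+\theta\cdot B\omega$ is admissible.
\end{lemma}
\begin{proof}
We may assume that $B\ne0$. Then $N=B^2-3cB\neq0$. Since $P\circ P=c^2+\frac13\theta\cdot B^2\omega$, the common zeros are given by
\begin{equation}\label{eq:common}
\theta\cdot B\omega=-c,\qquad\theta\cdot N\omega=0 .
\end{equation}
For each $\omega\in\Sigma$, the solutions $\theta\in\Sigma$ form a set of dimension at most one, because $c\ne0$. A three-dimensional component would therefore have infinite fibres over all $\omega$ in a non-empty Zariski open subset of $\Sigma$. That subset contains a real $\omega$ with $N\omega\ne0$. For this $\omega$, the equations \eqref{eq:common} either are inconsistent or define the complexification of a real line. Such a line meets $\Sigma$ in at most two points. This is a contradiction.
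\end{proof}

We make no claim yet that the series $\psi$ converges. However, \eqref{eq:gauge} implies two identities that do not involve $\psi$:
\begin{align}
A_1(\lambda,\theta,\theta)&=A_2(\lambda,\theta,\theta),\label{eq:forward}\\
A_2(\lambda,\theta,\eta)A_2(\lambda,\eta,\omega)A_1(\lambda,\theta,\omega)
&=A_1(\lambda,\theta,\eta)A_1(\lambda,\eta,\omega)A_2(\lambda,\theta,\omega).\label{eq:cocycle}
\end{align}
If $A_1$ and $A_2$ are Laurent series of functions that are meromorphic as in Lemma \ref{lem:analytic}, then these identities hold for all $\lambda$ and all $\theta,\eta,\omega\in\Sigma$.

\section{The deterministic inverse problem}\label{sec:deterministic}

We now prove Theorem \ref{th:main}. Throughout, $|A_1|=|A_2|$ on $(0,\infty)\times\Sph\times\Sph$. We normalize the Fourier transform by $\hat f(\xi)=(4\pi)^{-1}\int e^{-i\xi\cdot x}f(x)\,dx$.

\begin{lemma}\label{lem:triple}
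Let $f_1,f_2$ be non-zero, real, bounded and compactly supported, with $|\hat f_1|=|\hat f_2|$ on $\R^3$. Suppose that
\begin{equation}\label{eq:triple}
\hat f_2(\xi)\hat f_2(\zeta)\hat f_1(\xi+\zeta)=\hat f_1(\xi)\hat f_1(\zeta)\hat f_2(\xi+\zeta)
\end{equation}
either for all $\xi,\zeta\in\R^3$, or for all $\xi=k-k'$ and $\zeta=k'-k''$ with $k,k',k''\in\Null$. Then $f_2$ is a translate of $f_1$.
\end{lemma}
\begin{proof}
Let $\xi,\zeta\in\R^3$ be linearly independent. Take a triangle with vertices $z,z',z''\in\R^3$, such that $z-z'=\xi$ and $z'-z''=\zeta$ and the circumcentre is the origin. Let $s$ be its circumradius and $\nu$ its unit normal. For any $\mu\in\C$, the points
\begin{equation}\label{eq:triangle}
k=z+\mu\nu,\qquad k'=z'+\mu\nu,\qquad k''=z''+\mu\nu
\end{equation}
have the same differences, and $k\cdot k=k'\cdot k'=k''\cdot k''=s^2+\mu^2$. Taking $\mu=is$ shows that the second hypothesis implies the first.

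The meromorphic function $b=\hat f_2/\hat f_1$ thus satisfies $b(\xi+\zeta)=b(\xi)b(\zeta)$. Hence $\nabla b/b$ is constant and $b=e^{-ix_0\cdot\xi}$. The vector $x_0$ is real because $|b|=1$ on $\R^3$.
\end{proof}

\subsection{Reconstruction of a potential}

Let $V_1,V_2$ be in class (d). By assumption $A_1=P+O(\lambda)$, where $P\neq0$ is a real constant. Since the moduli agree, $A_2=P_2+O(\lambda)$ with $P_2\bar P_2=P^2$. By ($*$), $P_2$ is constant, and it is real by \eqref{eq:unitarity}. So $P_2=\pm P$.

At high frequency, the free resolvent $R_0(\lambda)$, cut off to a bounded set, has norm $O(\lambda^{-1})$ on $L^2$. Hence the Born series converges, and uniformly on $\Sph\times\Sph$
\begin{equation}\label{eq:born}
A_j(\lambda,\theta,\omega)=-\hat V_j(\lambda\theta-\lambda\omega)+O(\lambda^{-1}).
\end{equation}
In particular $|\hat V_1|=|\hat V_2|$ on $\R^3$.

Suppose that $P_2=P$. Theorem \ref{th:phase} gives \eqref{eq:cocycle}. Insert $(\lambda\theta,\lambda\eta,\lambda\omega)=(k,k',k'')$ from \eqref{eq:triangle}, with $\lambda^2=s^2+\mu^2$, and let $\mu\to+\infty$. By \eqref{eq:born} we obtain \eqref{eq:triple} for $V_1$ and $V_2$. Thus $V_2$ is a translate of $V_1$.

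It remains to exclude $P_2=-P$. In that case Theorem \ref{th:phase} applies to $A_1$ and $-\overline{A_2(\bar\lambda,\theta,\omega)}$, since the latter also satisfies \eqref{eq:unitarity}. The argument just given shows that $-V_2(-\,\cdot)$ is a translate of $V_1$. Moreover, \eqref{eq:forward} gives $\re A_1(\lambda,\theta,\theta)=-\re A_2(\lambda,\theta,\theta)$ for $\lambda>0$.

Let $a_V(\lambda)$ be the mean over $\theta$ of the forward amplitude of a potential $V$. It is invariant under Euclidean isometries. Therefore
\[
\re\big(a_V(\lambda)+a_{-V}(\lambda)\big)=0,\qquad V=V_1 .
\]
The terms of odd degree in $V$ cancel in the Born series for this sum. The terms of degree four and higher are $O(\lambda^{-3})$. Hence the real part of the quadratic term is $O(\lambda^{-3})$ as well. Up to a constant factor it equals
\[
\iint V(x)V(y)\frac{\cos\lambda|x-y|}{4\pi|x-y|}\,\frac{\sin\lambda|x-y|}{\lambda|x-y|}\,dx\,dy
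=\frac1{2\lambda}\int_0^\infty w(r)\sin(2\lambda r)\,dr,
\]
where $w(r)=\int_\Sph\int V(x)V(x+rp)\,dx\,dp$ is continuous and compactly supported. So the odd extension of $w$ has an integrable Fourier transform, and it must be continuous. This forces $\|V\|_{L^2}^2=w(0)=0$, which contradicts $P\ne0$. Theorem \ref{th:main} is proved in class (d).

\subsection{Reconstruction of a refractive index}

For media the leading term of $A$ need not be admissible. We then apply \eqref{eq:invariants} directly, at complex wave vectors.

Let $q$ be in class (a). Write $z=\lambda^2$, and let $G_z$ be convolution with the kernel $\cos(\lambda|x|)/(4\pi|x|)$. For small $z$ and all $k,k'\in\C^3$, define
\[
L(z,k,k')=\frac1{4\pi}\int e^{-ik\cdot x}\,q\,(I-zG_zq)^{-1}e^{ik'\cdot x}\,dx
=L_0+zL_1+O(z^2).
\]
This function is holomorphic, and
\[
L_0=\hat q(k-k'),\qquad
L_1=\frac1{(4\pi)^2}\iint e^{-ik\cdot x}\frac{q(x)q(y)}{|x-y|}e^{ik'\cdot y}\,dx\,dy .
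\]
Since the Coulomb kernel is positive definite,
\begin{equation}\label{eq:positive}
L_1(0,0)>0\qquad\text{if } q\neq0 .
\end{equation}
For functions of $(z,k,k')$ we put
\[
L^\vee(z,k,k')=L(z,-k,-k'),\qquad
(L\circ L')(z,k,k')=\int_\Sph L(z,k,\lambda p)L'(z,\lambda p,k')\,dp .
\]
The composition is even in $\lambda$, and hence holomorphic in $z$. For real arguments, $L$ is Hermitian and $\bar L=L^\vee$.

The outgoing free Green's function is the kernel of $G_z$ plus $\frac{i\lambda}{4\pi}\int_\Sph e^{i\lambda p\cdot x}dp$. With $k=\lambda\theta$ and $k'=\lambda\omega$, the Lippmann--Schwinger equation therefore gives $A=\lambda^2L+i\lambda^3L\circ A$. Iterating, we find that the decomposition \eqref{eq:EF} is
\[
E=\lambda^2\mathcal E,\quad F=\lambda^5\mathcal F,\qquad
\mathcal E=L+O(z^3),\quad\mathcal F=L\circ L+O(z^3),
\]
where $\mathcal E$ and $\mathcal F$ are holomorphic in $(z,k,k')$.

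Now consider $q_1$ and $q_2$. By \eqref{eq:invariants} and analytic continuation,
\begin{align}
\mathcal E_1\mathcal E_1^\vee&=\mathcal E_2\mathcal E_2^\vee+O(z^3),\label{eq:I}\\
\mathcal E_1^\vee\mathcal F_1-\mathcal E_1\mathcal F_1^\vee
&=\mathcal E_2^\vee\mathcal F_2-\mathcal E_2\mathcal F_2^\vee,\label{eq:II}
\end{align}
whenever $k\cdot k=k'\cdot k'=z$ and $z\neq0$ is small. Every point of $\Null\times\Null$ is a limit of such pairs $(k,k')$ as $z\to0$. Every real $\xi$ has the form $k-k'$ with $k,k'\in\Null$. Letting $z\to0$ in \eqref{eq:I}, we obtain
\begin{equation}\label{eq:modulus}
\hat q_1(\xi)\hat q_1(-\xi)=\hat q_2(\xi)\hat q_2(-\xi),\qquad\xi\in\C^3 .
\end{equation}
So either $q_1=q_2=0$, or $\hat q_1$ and $\hat q_2$ vanish at the origin to the same finite order $d\ge0$.

\medskip\noindent\emph{The case $d\ge3$.}
Both amplitudes have the form $\lambda^4L_1(0,0)+O(\lambda^5)$. The two constants have the same modulus and are positive by \eqref{eq:positive}, so they are equal. Theorem \ref{th:phase} gives \eqref{eq:cocycle}. Divide it by $\lambda^6$, and let $\lambda\to0$ with $\lambda\theta$, $\lambda\eta$ and $\lambda\omega$ tending to three given points of $\Null$. We get \eqref{eq:triple} on null vectors, and Lemma \ref{lem:triple} applies.

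\medskip\noindent\emph{The case $d\le2$.}
Write $\hat q_j(\xi)=(\xi\cdot\xi)^nf_j(\xi)$, where $f_j$ is entire and does not vanish identically on $\Null$. Then $n\in\{0,1\}$, and $n$ is the same for $j=1,2$ by \eqref{eq:modulus}. If $k\cdot k=z$ and $p\in\Sph$, then
\[
(k-\lambda p)\cdot(k-\lambda p)=-2\lambda\,k\cdot p+2z .
\]
Since $n\le1$, it follows that for the $j$th medium
\[
L(z,k,\lambda p)=(-2\lambda\,k\cdot p)^nf_j(k)+O(\lambda^{n+1}),
\]
and similarly in the other variable. As $z\to0$, we therefore have
\[
\mathcal E_j\to(-2k\cdot k')^nf_j(k-k'),\qquad
z^{-n}\mathcal F_j\to\big(\tfrac43k\cdot k'\big)^nf_j(k)f_j(-k').
\]
On $\Null\times\Null$ define
\[
t_j(k,k')=f_j(k'-k)f_j(k)f_j(-k').
\]
Then \eqref{eq:II} gives $t_1-t_1^\vee=t_2-t_2^\vee$, and \eqref{eq:modulus} gives $t_1t_1^\vee=t_2t_2^\vee$. Consequently
\[
(t_2-t_1)(t_2+t_1^\vee)=0 .
\]
Since $\Null\times\Null$ is irreducible, one of the two factors vanishes identically.

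Let $b=\hat q_2/\hat q_1=f_2/f_1$. By \eqref{eq:modulus}, $b(\xi)b(-\xi)=1$. If $t_2=t_1$, then
\begin{equation}\label{eq:b}
b(k-k')=b(k)b(-k')
\end{equation}
as meromorphic functions on $\Null\times\Null$. This implies \eqref{eq:triple} on null vectors, so $q_2$ is a translate of $q_1$.

Suppose instead that $t_2=-t_1^\vee$. The right side is the function $t$ formed from $-q_1(-\,\cdot)$. By the preceding argument, $q_2$ is a translate of $-q_1(-\,\cdot)$. Translations do not affect the data, so we may assume that
\[
q_1=q,\qquad q_2(x)=-q(-x).
\]
We shall show that \eqref{eq:b} holds in this case too. Let $L_0$ and $L_1$ refer to $q$, and put $F_0=L_0\circ L_0$ and $F_1=L_0\circ L_1+L_1\circ L_0$. Modulo $O(z^2)$,
\begin{align*}
\mathcal E_1&=L_0+zL_1,&\mathcal F_1&=F_0+zF_1,\\
\mathcal E_2&=-L_0^\vee+zL_1^\vee,&\mathcal F_2&=F_0^\vee-zF_1^\vee .
\end{align*}
Insert these in \eqref{eq:I} and \eqref{eq:II}. The terms without an explicit factor $z$ cancel identically. Dividing by $z$ and letting $z\to0$, we obtain on $\Null\times\Null$
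\begin{gather}
L_0L_1^\vee+L_0^\vee L_1=0,\label{eq:twin1}\\
K=K^\vee,\qquad\text{where }K=L_1^\vee F_0+L_0^\vee F_1 .\label{eq:twin2}
\end{gather}
Here, at $z=0$,
\[
F_0=\hat q(k)\hat q(-k'),\qquad
F_1=L_0(k,0)L_1(0,k')+L_1(k,0)L_0(0,k').
\]

Take the lowest order term of \eqref{eq:twin1} at the origin. By \eqref{eq:positive}, the lowest order Taylor term of $\hat q$ is an odd polynomial. Hence $d=1$. In particular $\hat q(0)=0$, and $\hat q$ does not vanish identically on $\Null$.

We have $b(\xi)=-\hat q(-\xi)/\hat q(\xi)$. Together with \eqref{eq:twin1}, this gives
\[
L_0^\vee=-b(k-k')L_0,\qquad L_1^\vee=b(k-k')L_1 .
\]
These identities remain valid on $\{k=0\}$ and on $\{k'=0\}$, because $\hat q\not\equiv0$ on $\Null$. It follows that
\[
F_0^\vee=b(k)b(-k')F_0,\qquad F_1^\vee=-b(k)b(-k')F_1 .
\]
So \eqref{eq:twin2} becomes
\[
\big(b(k-k')-b(k)b(-k')\big)\big(L_1F_0-L_0F_1\big)=0 .
\]
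At $k=k'$ the second factor equals $L_1(k,k)\hat q(k)\hat q(-k)$. By \eqref{eq:positive}, this does not vanish identically on $\Null$. Hence \eqref{eq:b} holds, and $q_2$ is a translate of $q_1$. Theorem \ref{th:main} is proved in class (a).

\subsection{Reconstruction of an obstacle or a Riemannian metric}

We turn to the classes (b), (c) and (e). By Lemma \ref{lem:rayleigh}, a slow metric has zero amplitude only if it equals $e$. So we may assume that $g_j\ne e$.

The leading coefficients $P_1$ and $P_2$ in Lemma \ref{lem:rayleigh} are real, and $P_1^2=P_2^2$. Their mean values $c$ have the same sign, so $P_1=P_2=:P$. By Lemma \ref{lem:admissible} and Theorem \ref{th:phase}, $A_1$ and $A_2$ are gauge equivalent. We must show that the gauge is a translation. The reason is that plane waves which grow in time are always scattered.

\begin{lemma}\label{lem:scatter}
For an obstacle, or for a slow metric $g\ne e$, there is a dense open set $\Gamma\subset\Sph$ such that $A(\lambda,\cdot,\omega)\not\equiv0$ whenever $\omega\in\Gamma$ and $\im\lambda>0$.
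\end{lemma}
\begin{proof}
Suppose that $A(\lambda,\cdot,\omega)=0$. Expanding the scattered wave in spherical Hankel functions shows that $u=e^{i\lambda\ell}$ outside a ball, where $\ell(x)=\omega\cdot x$. For an obstacle, this equality extends to the whole exterior by analyticity. But the plane wave has no zeros, and its normal derivative is non-zero at a boundary point with normal $\omega$. So we can take $\Gamma=\Sph$.

For a metric, write $u=e^{i\lambda\ell}v$. Then $v=1$ outside a ball, and
\[
\Delta_gv+2i\lambda\langle d\ell,dv\rangle_g+i\lambda(\Delta_g\ell)v+\lambda^2(1-|d\ell|_g^2)v=0 .
\]
Multiply by $\bar v/\lambda$, integrate over a large Euclidean ball, and take the imaginary part. The two middle terms give the integral of $\dive_g(|v|^2\nabla_g\ell)$, which is zero. What remains is
\[
\im\lambda\int\Big(|\lambda|^{-2}|dv|_g^2+(1-|d\ell|_g^2)|v|^2\Big)\,dV_g=0 .
\]
Since $g\ge e$, we have $|d\ell|_g\le1$. Hence $v=1$ and $|d\ell|_g=1$ everywhere. Choose $x_*$ with $g(x_*)\ne e$. The last equality can hold only if $\omega$ lies in the kernel of $I-g(x_*)^{-1}$, which is a proper subspace. Let $\Gamma$ be its complement in $\Sph$.
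\end{proof}

\begin{proposition}\label{prop:translation}
There is $x_0\in\R^3$ such that $A_2=e^{i\lambda x_0\cdot(\omega-\theta)}A_1$ for all $\lambda$, $\theta$ and $\omega$.
\end{proposition}
\begin{proof}
Let $\Gamma$ be the intersection of the two sets given by Lemma \ref{lem:scatter}. Fix $\eta,\omega\in\Gamma$ with $P(\eta,\omega)\ne0$. By \eqref{eq:cocycle}, the meromorphic function
\[
b(\lambda)=\frac{A_2(\lambda,\eta,\omega)}{A_1(\lambda,\eta,\omega)}
\]
satisfies
\[
b(\lambda)A_2(\lambda,\theta,\eta)A_1(\lambda,\theta,\omega)
=A_1(\lambda,\theta,\eta)A_2(\lambda,\theta,\omega),\qquad\theta\in\Sph .
\]
Given $\lambda$ with $\im\lambda>0$, Lemma \ref{lem:scatter} and analyticity provide a $\theta$ for which all four amplitudes are non-zero. Thus $b$ has no zeros or poles in the upper half-plane. Since $|b|=1$ on $\R$, reflection shows that $b$ is entire and has no zeros.

By \eqref{eq:upper} and Lemma \ref{lem:growth} in the appendix, $\log b$ is a polynomial of degree at most three. The Taylor series of $b$ at zero is $\exp(i\psi(\lambda,\eta)-i\psi(\lambda,\omega))$. As $(\eta,\omega)$ ranges over an open set, the polynomials $\psi_j$ with $j>3$ are constant, and we may discard them. Then $\psi$ is a polynomial in $(\lambda,\theta)$, and \eqref{eq:gauge} holds as an identity of functions.

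Now fix a small $\lambda>0$, so that $A_1(\lambda,\cdot,\cdot)\not\equiv0$. Take $\theta_0,\omega\in\Sph$ with $A_1(\lambda,\theta_0,\omega)\ne0$, and take $v\in\Null$ with $v\cdot\theta_0=0$. The vectors $v$ that arise in this way are dense in $\Null$. The line $\theta_0+tv$, $t\in\C$, lies in $\Sigma$. By \eqref{eq:gauge} and \eqref{eq:type}, the function
\[
t\mapsto\exp\big(i\psi(\lambda,\theta_0+tv)\big)
\]
is a quotient of two entire functions of exponential type at most $r_0\lambda|v|$. Its Nevanlinna characteristic at radius $r$ is therefore at most $2r_0\lambda|v|r+O(1)$. Hence $\psi(\lambda,\theta_0+tv)$ is affine in $t$, and its slope has modulus at most $2\pi r_0\lambda|v|$.

Expand $\psi(\lambda,\cdot)$ in homogeneous harmonic polynomials. The top term, say of degree $a$, does not vanish identically on $\Null$, and its value at $v$ is the coefficient of $t^a$. It follows that $a\le1$. So, up to a function of $\lambda$ alone,
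\[
\psi(\lambda,\theta)=-\lambda\,x(\lambda)\cdot\theta,
\]
where $x(\lambda)$ is a polynomial with coefficients in $\R^3$. The bound on the slope holds for every $\lambda>0$ with $A_1(\lambda,\cdot,\cdot)\not\equiv0$, that is, outside a discrete set. It gives $|x(\lambda)\cdot v|\le2\pi r_0|v|$ for all $v\in\Null$. Thus $x(\lambda)$ is bounded on $(0,\infty)$, and so it is constant.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:main}]
By Proposition \ref{prop:translation} and \eqref{eq:translation}, we may translate the first scatterer so that $A_1=A_2$. For obstacles, Theorem \ref{th:obstacle} in the appendix gives $\Omega_1=\Omega_2$.

For metrics, let $U$ be the exterior of a ball that contains the supports of $g_1-e$ and $g_2-e$. By Rellich's lemma, the total fields $u_1$ and $u_2$ agree in $U$. Let $\mathcal G_j(\lambda;x,y)$ be the kernel of the resolvent. By symmetry of this kernel, the far field of $\mathcal G_j(\lambda;\cdot,y)$ in the direction $\theta$ is $u_j(\lambda,y,-\theta)/4\pi$. A second use of Rellich's lemma gives $\mathcal G_1=\mathcal G_2$ on $U\times U$ for $\lambda>0$. By analyticity this also holds for $\im\lambda>0$. Inverting the Laplace transform, we see that the source-to-solution maps of the two wave equations agree on $U$. Both metrics are complete, so they are isometric by Theorem \ref{th:HLOS} in the appendix.
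\end{proof}

\section{Appendix}

We first state the three theorems quoted above.

\begin{theorem}[{\cite[p.~94]{CL}}]\label{th:ergodic}
Let $Z_s$, $s\ge0$, be a centred real process with continuous covariance. Suppose that $|\expec\, Z_sZ_{s+r}|\le C(1+r)^{-\epsilon}$ for some $\epsilon>0$ and all $s,r\ge0$. Then $T^{-1}\int_0^TZ_s\,ds\to0$ almost surely as $T\to\infty$.
\end{theorem}

\begin{theorem}[{\cite[Sec.~5.1]{CK}}]\label{th:obstacle}
Two sound-soft obstacles, or two sound-hard obstacles, coincide if their amplitudes agree on $\Sph\times\Sph$ at one frequency $\lambda>0$.
\end{theorem}

\begin{theorem}[{\cite[Thm.~2]{HLOS}}]\label{th:HLOS}
Let $(N,g)$ be a connected complete Riemannian manifold of dimension at least two, and let $U\subset N$ be open and non-empty. For $f\in C_0^\infty((0,\infty)\times U)$, let $w^f$ solve $\p_t^2w-\Delta_gw=f$ with zero initial data. Then $U$ and the map $f\mapsto w^f|_{(0,\infty)\times U}$ determine $(N,g)$ up to an isometry.
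\end{theorem}

The last lemma is a routine consequence of Harnack's inequality. We write $y=\im\lambda$.

\begin{lemma}\label{lem:growth}
Let $f_1,f_2\not\equiv0$ be holomorphic in $y>0$, with
\[
|f_j(\lambda)|\le C(1+|\lambda|)^2y^{-2}e^{2r_0y}.
\]
Suppose that $b=f_2/f_1$ extends to an entire function without zeros, and that $|b|=1$ on $\R$. Then $\log b$ is a polynomial of degree at most three.
\end{lemma}
\begin{proof}
Fix $\lambda_0$ with $\im\lambda_0\ge1$ and $f_1(\lambda_0)\ne0$. Let $0<\delta\le1/2$. For a small $c>0$ independent of $\delta$, the functions
\[
c\,\delta^2e^{2ir_0\lambda}(\lambda+i)^{-2}f_j(\lambda),\qquad j=1,2,
\]
are bounded by one in $y>\delta$. They have the same zeros. Dividing both by the common Blaschke product, we get $\log|b|=h_1-h_2$ in $y>\delta$. Here $h_j\ge0$ is harmonic and $h_j(\lambda_0)\le C\log(1/\delta)$. Harnack's inequality gives
\[
h_j(\lambda)\le C\log(1/\delta)\,\frac{(1+|\lambda|)^2}{y-\delta}.
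\]
Choose $\delta=\min(y,1)/2$, and recall that $\log|b|$ is odd in $y$. We obtain
\[
\big|\log|b|\big|\le C(1+|\lambda|)^2(1+|y|^{-2}),\qquad y\ne0.
\]
The gradient estimate for harmonic functions then gives $|b'/b|\le C(1+|\lambda|)^2(1+|y|^{-3})$. The function $|b'/b|^{1/4}$ is subharmonic in $\C$, and $|y|^{-3/4}$ is locally integrable. Averaging over unit discs yields $|b'/b|\le C(1+|\lambda|)^2$. The claim follows from Liouville's theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} M.~I. Belishev and Y.~V. Kurylev.
To the reconstruction of a Riemannian manifold via its spectral data (BC-method).
{\em Comm. Partial Differential Equations}, 17:767--804, 1992.

\bibitem{BM} D.~Bessis and A.~Martin.
A theorem of uniqueness.
{\em Nuovo Cimento A}, 52:719--726, 1967.

\bibitem{CS} K.~Chadan and P.~C. Sabatier.
{\em Inverse Problems in Quantum Scattering Theory}. Second edition. Springer, 1989.

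\bibitem{CK} D.~Colton and R.~Kress.
{\em Inverse Acoustic and Electromagnetic Scattering Theory}. Fourth edition. Springer, 2019.

\bibitem{CL} H.~Cram\'er and M.~R. Leadbetter.
{\em Stationary and Related Stochastic Processes}. Wiley, 1967.

\bibitem{Crichton} J.~H. Crichton.
Phase-shift ambiguities for spin-independent scattering.
{\em Nuovo Cimento A}, 45:256--258, 1966.

\bibitem{DK} G.~Dassios and R.~Kleinman.
{\em Low Frequency Scattering}. Oxford University Press, 2000.

\bibitem{DZ} S.~Dyatlov and M.~Zworski.
{\em Mathematical Theory of Scattering Resonances}. American Mathematical Society, 2019.

\bibitem{GP} J.~Garnier and G.~Papanicolaou.
{\em Passive Imaging with Ambient Noise}. Cambridge University Press, 2016.

\bibitem{HLOS} T.~Helin, M.~Lassas, L.~Oksanen, and T.~Saksala.
Correlation based passive imaging with a white noise source.
{\em J. Math. Pures Appl.}, 116:132--160, 2018.

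\bibitem{IM} C.~Itzykson and A.~Martin.
Phase-shift ambiguities for analytic amplitudes.
{\em Nuovo Cimento A}, 17:245--287, 1973.

\bibitem{Kli} M.~V. Klibanov.
Phaseless inverse scattering problems in three dimensions.
{\em SIAM J. Appl. Math.}, 74:392--410, 2014.

\bibitem{KliRom} M.~V. Klibanov and V.~G. Romanov.
Reconstruction procedures for two inverse scattering problems without the phase information.
{\em SIAM J. Appl. Math.}, 76:178--196, 2016.

\bibitem{KR} R.~Kress and W.~Rundell.
Inverse obstacle scattering with modulus of the far field pattern as data.
In {\em Inverse Problems in Medical Imaging and Nondestructive Testing}, pages 75--92. Springer, 1997.

\bibitem{Lipscomb} W.~N. Lipscomb.
Relative phases of diffraction maxima by multiple reflection.
{\em Acta Cryst.}, 2:193--194, 1949.

\bibitem{LZ} X.~Liu and B.~Zhang.
Unique determination of a sound-soft ball by the modulus of a single far field datum.
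{\em J. Math. Anal. Appl.}, 365:619--624, 2010.

\bibitem{Majda} A.~Majda.
High frequency asymptotics for the scattering matrix and the inverse problem of acoustical scattering.
{\em Comm. Pure Appl. Math.}, 29:261--291, 1976.

\bibitem{Martin} A.~Martin.
Construction of the scattering amplitude from the differential cross-sections.
{\em Nuovo Cimento A}, 59:131--152, 1969.

\bibitem{Newton} R.~G. Newton.
Determination of the amplitude from the differential cross section by unitarity.
{\em J. Math. Phys.}, 9:2050--2055, 1968.

\bibitem{Nov1} R.~G. Novikov.
Formulas for phase recovering from phaseless scattering data at fixed frequency.
{\em Bull. Sci. Math.}, 139:923--936, 2015.

\bibitem{Nov2} R.~G. Novikov.
Explicit formulas and global uniqueness for phaseless inverse scattering in multidimensions.
{\em J. Geom. Anal.}, 26:346--359, 2016.

\bibitem{XZZ} X.~Xu, B.~Zhang, and H.~Zhang.
Uniqueness in inverse scattering problems with phaseless far-field data at a fixed frequency.
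{\em SIAM J. Appl. Math.}, 78:1737--1753, 2018.

\bibitem{YI} J.~I. Yellott and G.~J. Iverson.
Uniqueness properties of higher-order autocorrelation functions.
{\em J. Opt. Soc. Amer. A}, 9:388--404, 1992.

\bibitem{ZG} D.~Zhang and Y.~Guo.
Uniqueness results on phaseless inverse acoustic scattering with a reference ball.
{\em Inverse Problems}, 34:085002, 2018.

\end{thebibliography}

\end{document}
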